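\documentclass[leqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\acou}[2]{\langle #1,#2\rangle}
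\numberwithin{equation}{section}

\begin{document}

\title[Noncommutative tori and manifolds of Kummer type]{Instantons on Noncommutative Tori and Hyperk\"ahler Manifolds of Kummer Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Noncommutative tori, instantons, hyperk\"ahler manifolds, Torelli theorem}
\subjclass[2020]{58B34, 53C26, 53C07, 14J42}

\begin{abstract}
We identify the moduli spaces of instantons on irrational noncommutative $4$-tori as Riemannian manifolds. For a primitive $K$-theory class of square at least $6$, and away from an explicit set of walls, the universal cover of the moduli space is the product of $\R^8$ with a compact hyperk\"ahler manifold of generalized Kummer type. We compute the periods of this manifold in terms of the deformation matrix and the flat metric. We deduce that every Ricci-flat K\"ahler metric on every manifold of generalized Kummer type of complex dimension at least $4$ arises in this way, up to scale. Ordinary tori only produce countably many subfamilies of codimension three.
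\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to determine the geometry of the moduli spaces of instantons on noncommutative $4$-tori. These spaces turn out to account for all the Ricci-flat metrics in one of Beauville's two series of compact irreducible hyperk\"ahler manifolds~\cite{Be}.

Connes' note~\cite{Co} introduced two things on noncommutative tori: a pseudodifferential calculus, and connections on projective modules. The linear elliptic theory that comes out of the calculus was worked out by Ha, Lee and Ponge~\cite{HLP}. It includes Sobolev spaces, elliptic regularity and Fredholm properties, and it provides a framework for partial differential equations on these spaces. The basic nonlinear equation attached to connections is the Yang--Mills equation, and one would like to know what geometry its spaces of solutions carry.

On noncommutative $2$-tori, Connes and Rieffel~\cite{CR} showed that the minima of the action have constant curvature and are parametrized by symmetric products of an ordinary torus. Connections of constant curvature are also understood in higher dimension~\cite{AS,NeSv}, but most modules do not admit any. In dimension $4$ their place is taken by instantons, which also arise in Matrix theory~\cite{CDS}. Nekrasov and Schwarz~\cite{NS} found that on noncommutative $\R^4$ the small instanton singularities of the moduli space are resolved. Instantons on noncommutative $4$-tori were studied by Astashkevich, Nekrasov and Schwarz~\cite{ANS}, who constructed a Nahm transform for them. For the local theory on toric noncommutative manifolds see~\cite{BLS}.

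Let $\theta$ be a real anti-symmetric $4\times4$ matrix. We call it \emph{irrational} when at least one entry is irrational. The group $K_0$ of the smooth noncommutative torus $\cA_\theta$ is identified with the lattice $L=\Lambda^{\mathrm{ev}}\Z^4$, which carries an even unimodular form of signature $(4,4)$. A class $v\in L$ has a Chern character $e^{\iota_\theta}v=(r,c,d)$, where $\iota_\theta$ is contraction with $\theta$. Given a flat metric $g$, an \emph{instanton} is a Hermitian connection whose curvature has scalar self-dual part. We denote by $M(v;\theta,g)$ the moduli space of instantons of class $v$, with its $L^2$-metric. When $r>0$ we attach to these data the positive $3$-plane
\begin{equation}\label{eq:W}
 W(\theta,g)=\left\{e^{-\iota_\theta}\big(0,\ \omega,\ r^{-1}c\wedge\omega\big);\ \omega\in\Lambda^+_g\right\}\subset v^\perp\otimes\R .
\end{equation}
A positive $3$-plane in $v^\perp\otimes\R$ is called \emph{regular} when it is not orthogonal to any $w\in L$ such that
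\begin{equation}\label{eq:wall}
 \acou ww\geq0,\qquad \acou{v-w}{v-w}\geq 0,\qquad \acou{w}{v-w}>0 .
\end{equation}
This removes a locally finite family of walls of codimension $3$.

Let $S$ be a complex $2$-torus and $n\geq 3$. A fibre of the summation map $\op{Hilb}^n(S)\to S$ is a generalized Kummer manifold. A compact K\"ahler manifold which is deformation equivalent to it is said to be of \emph{Kummer type}. It has complex dimension $2n-2$, and its second cohomology group carries the Beauville--Bogomolov form, of signature $(3,4)$. Its Ricci-flat K\"ahler metrics are hyperk\"ahler. Up to scale they depend on $12$ real parameters.

\begin{theorem}\label{thm:A}
Let $v\in L$ be primitive with $\acou vv=2n\geq6$. Assume that $\theta$ is irrational, that $r>0$, and that $W(\theta,g)$ is regular.
\begin{enumerate}
\item $M(v;\theta,g)$ is a compact hyperk\"ahler manifold diffeomorphic to $\T^4\times\op{Hilb}^n(\T^4)$. Its universal cover is isometric to $\R^8\times K(v;\theta,g)$, where $K(v;\theta,g)$ is of Kummer type and has complex dimension $2n-2$.
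\item There is an isometry of lattices $v^\perp\simeq H^2(K(v;\theta,g),\Z)$ which carries $W(\theta,g)$ onto the span of the three K\"ahler classes.
\item Up to homothety, $K(v;\theta,g)$ depends only on $W(\theta,g)$. Conversely, it determines $W(\theta,g)$ up to the action of $O(v^\perp)$.
\end{enumerate}
\end{theorem}

Our main result says that this construction misses nothing.

\begin{theorem}\label{thm:B}
Let $n\geq3$ and $v=(1,0,-n)$. Let $X$ be any manifold of Kummer type of complex dimension $2n-2$, equipped with any Ricci-flat K\"ahler metric. Then there is a pair $(\theta,g)$ satisfying the assumptions of Theorem~\ref{thm:A} such that $X$ is homothetic to $K(v;\theta,g)$. The homothety is holomorphic for one of the complex structures of $K(v;\theta,g)$.
\end{theorem}

Theorem~\ref{thm:B} is a compact analogue of Kronheimer's theorem that all hyperk\"ahler ALE $4$-manifolds are hyperk\"ahler quotients~\cite{Kr}. The closest earlier results are those of Mukai~\cite{Mu} and Yoshioka~\cite{Yo1} on moduli spaces of sheaves on abelian surfaces, and we make essential use of them. An ordinary flat torus has only $9$ conformal parameters, so such moduli spaces cannot give the general metric (see Remark~\ref{rmk:rational}). The matrix $\theta$ adds $6$ parameters. Three of them supply the missing directions, and the other three have no effect on $K(v;\theta,g)$.

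On physical grounds, Dijkgraaf~\cite{Di} predicted a description of the periods of D-brane moduli spaces in a $B$-field by a positive $3$-plane in $v^\perp$. The redundancy of three parameters is in line with the background independence found by Seiberg and Witten~\cite{SW}. A gauge-theoretic construction of K3 metrics was proposed by Kachru, Tripathy and Zimet~\cite{KTZ}. In algebraic geometry, the idea that a general hyperk\"ahler manifold should be a moduli space on a noncommutative surface appears in the work of Markman and Mehrotra~\cite{MM}. A categorical version for projective manifolds of Kummer type has been announced by Bayer, Perry, Pertusi and Zhao. The present results concern the Ricci-flat metrics themselves, and do not require projectivity.

The analytic starting point is the Sobolev embedding theorem of~\cite{HLP}. Like the finer embeddings of~\cite{XXY,STTZ}, it holds with constants independent of $\theta$. We observe that at the critical exponent the constant tends to zero at high frequencies when $\theta$ is irrational (Proposition~\ref{prop:Bernstein}). To use this we need a substitute for Uhlenbeck's local gauges~\cite{Uh}, since a noncommutative torus has no small balls. We obtain one by averaging parallel transport (Propositions~\ref{prop:covariant} and~\ref{prop:frame}). It follows that the moduli spaces depend continuously on $(\theta,g)$ near any irrational $\theta$, in the smooth topology. At the nearby rational parameters they are moduli spaces of stable bundles on abelian surfaces, whose periods can be computed. A discreteness argument shows that these computations fit together, and Verbitsky's Torelli theorem~\cite{Ve} then gives Theorem~\ref{thm:B}. We do not treat imprimitive classes, the cases $n\leq2$, or the singular spaces on the walls.

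The plan is the following. Section~\ref{sec:tori} fixes notation and describes the map $W$. In Section~\ref{sec:Bernstein} we prove the improved Bernstein inequality. In Section~\ref{sec:frames} we construct frames by parallel transport, and in Section~\ref{sec:compact} we use them to prove a compactness theorem. Section~\ref{sec:moduli} deals with the dependence of the moduli spaces on the parameters, and Section~\ref{sec:rational} with rational parameters. The two theorems are proved in Section~\ref{sec:periods}.

\section{Noncommutative Tori and Instantons}\label{sec:tori}
This section gathers the definitions, and the elementary facts about the planes~\eqref{eq:W}.

\subsection{The Smooth noncommutative torus}
We use the notation of~\cite{HLP} in dimension $4$. We rescale the unitaries $U^k$, $k\in\Z^4$, by phases so that
\[
 U^kU^m=e^{i\pi m\cdot\theta k}U^{k+m},\qquad (U^k)^*=U^{-k}.
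\]
The algebra $\cA_\theta$ consists of the series $y=\sum y_kU^k$ with $(y_k)\in\cS:=\cS(\Z^4)$. We set $\partial_j=2\pi i\delta_j$ and $\alpha_s(U^k)=e^{2\pi ik\cdot s}U^k$. The trace is $\tau(y)=y_0$, the $C^*$-norm is $\|\cdot\|$, and $\|\cdot\|_s$ is the norm of the Sobolev space $\cH^{(s)}$. We write $\cH=\cH^{(0)}$. On matrices $\tau$ stands for $\tau\otimes\op{Tr}$, and $\|y\|_0^2=\tau(y^*y)$.

Thus all the $\cA_\theta$ have the same underlying Fr\'echet space $\cS$. The structure constants have modulus $1$. Hence the spaces $\cH^{(s)}$, $s>2$, and the polynomially weighted $\ell^1$-spaces are Banach algebras with constants independent of $\theta$, and the product $yz$ is jointly continuous in $(\theta,y,z)$. As $|y_k|\leq\|y\|\leq\sum|y_k|$, a sequence $y_i\in\cA_{\theta_i}$ is bounded in $\cS$ if and only if all the norms $\|\partial^\alpha y_i\|$ are bounded in $i$. It then has a convergent subsequence.

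The elliptic operators that we shall meet have principal parts with constant coefficients. Their lower order coefficients are left and right multiplications, which are bounded on every Sobolev space. Therefore the elliptic estimates, the regularity theorem and the Fredholm property follow as in~\cite[\S\S9--12]{HLP}. The constants depend only on the principal part and on bounds in $\cS$ for the coefficients.

\subsection{Connections}
By a \emph{module} we mean a nonzero right module $E=p\cA_\theta^N$, where $p\in M_N(\cA_\theta)$ is a selfadjoint projection, with the inner product $\xi^*\eta$. Its endomorphism algebra is $\cB=pM_N(\cA_\theta)p$, and its $L^2$-completion is $\cH_E=p\cH^N$. A (Hermitian) \emph{connection} is a family $\nabla_j=p\partial_j+a_j$, where $a_j\in\cB$ is skew-adjoint. It is the restriction to $E$ of the operators $\partial_j+\tilde a_j$ on $\cA_\theta^N$, where $\tilde a_j=a_j+[p,\partial_jp]$. These operators commute with $p$.

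For $y\in\cB$ we write $\nabla_jy=[\nabla_j,y]$. This is a $*$-derivation, and $\tau(\nabla_jy)=0$. For a word $J=(j_1,\ldots,j_l)$ we set $\nabla_J=\nabla_{j_1}\cdots\nabla_{j_l}$ and $|J|=l$. The curvature is $F_{jk}=[\nabla_j,\nabla_k]\in\cB$, and we set $\|F\|=\max\|F_{jk}\|$. Isomorphisms are unitary module maps that intertwine the connections. The parallel endomorphisms form a finite dimensional $*$-algebra, and we call $\nabla$ \emph{irreducible} when this algebra is $\C$.

\subsection{Chern character and instantons}
Let $\Lambda^j$ be the space of constant $j$-forms on $\R^4$, and identify $\Lambda^4$ with $\R$. We equip $L=\Lambda^{\mathrm{ev}}\Z^4$ with the form
\[
 \acou{\mu}{\mu'}=\mu_2\wedge\mu_2'-\mu_0\mu_4'-\mu_4\mu_0' .
\]
The map $e^{\iota_\theta}$ is an isometry of $L_\R=L\otimes\R$. By a theorem of Elliott~\cite{El} (see also~\cite{Ri}), the Chern character $\op{Ch}(E)=\tau(e^{iF/2\pi})$ is an isomorphism from $K_0(\cA_\theta)$ onto $e^{\iota_\theta}L$. The sign of $\iota_\theta$ depends on conventions and plays no role here. The \emph{class} of $E$ is the element $\mu\in L$ such that $\op{Ch}(E)=e^{\iota_\theta}\mu$. We write
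\[
 e^{\iota_\theta}\mu=\big(r_\theta(\mu),c_\theta(\mu),d_\theta(\mu)\big).
\]
For irrational $\theta$, every class with $r_\theta>0$ is represented by exactly one module up to isomorphism~\cite{Ri}.

By a \emph{flat metric} $g$ we mean an inner product on $\R^4$ of determinant $1$. The map $g\mapsto\Lambda_g^+$ identifies flat metrics with the $3$-planes in $\Lambda^2$ on which the wedge product is positive definite.

\begin{definition}[\cite{ANS}]
A connection is an \emph{instanton} when $F^+\in\Lambda^+_g\otimes\C1$.
\end{definition}

Let $E$ have class $\mu$ and Chern character $(r,c,d)$. Write $\frac{i}{2\pi}F=r^{-1}c+F^\circ$, so that $\tau(F^\circ)=0$. Then
\[
 \|(F^\circ)^-\|_0^2-\|(F^\circ)^+\|_0^2=-\tau(F^\circ\wedge F^\circ)=r^{-1}c\wedge c-2d=r^{-1}\acou\mu\mu .
\]
An instanton is characterized by $(F^\circ)^+=0$. It therefore satisfies
\begin{equation}\label{eq:action}
 \acou\mu\mu\geq0,\qquad \|F\|_0^2=4\pi^2r^{-1}\big(|c|^2+\acou\mu\mu\big).
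\end{equation}
Since $d_\nabla F=0$ and $d_\nabla F^+=0$, it also satisfies the Yang--Mills equation $d_\nabla^*F=0$.

\subsection{Periods and walls}
From now on $v\in L$ is primitive and $\acou vv=2n\geq6$. Let $\cQ$ be the set of pairs $x=(\theta,g)$ such that $r_\theta(v)>0$. For $x\in\cQ$ we denote by $M_x$ the set of isomorphism classes of pairs $(E,\nabla)$, where $E$ has class $v$ and $\nabla$ is an instanton.

Let $\mathbb G$ be the $12$-dimensional manifold of positive $3$-planes in $v^\perp\otimes\R$. For $W\in\mathbb G$, the orthogonal complement $W^\perp\subset L_\R$ has signature $(1,4)$ and contains $v$. We set
\[
 C_W=\{y\in W^\perp;\ \acou yy\geq0,\ \acou yv\geq0\}.
\]
The vector $\pi_\theta=e^{-\iota_\theta}(0,0,1)$ is null and $r_\theta(\mu)=-\acou{\mu}{\pi_\theta}$. The map $\theta\mapsto\pi_\theta$ is a diffeomorphism onto the set of null vectors with top component $1$. Note that $-\pi_\theta\in C_{W(x)}$.

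\begin{lemma}\label{lem:W}
The following holds.
\begin{enumerate}
\item $\cQ$ is connected, and $W:\cQ\to\mathbb G$ is a submersion.
\item If $v_4<0$, then every element of $\mathbb G$ is equal to $W(\theta,g)$ for some irrational $\theta$ and some $g$.
\item The non-regular planes form a locally finite union of closed submanifolds of codimension $3$.
\item If $W$ is regular, then $v$ is not the sum of two nonzero elements of $L\cap C_W$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $v_4=0$, then $r_\theta(v)$ is a nonconstant affine function of $\theta$. Otherwise it is, after a translation, the sum of a constant and a quadratic form of signature $(3,3)$. In both cases it is positive on a nonempty connected set.

The map $\omega\mapsto e^{-\iota_\theta}(0,\omega,r^{-1}c\wedge\omega)$ is an isometry from $\Lambda^2$ onto $\{v,\pi_\theta\}^\perp$. Thus, for fixed $\theta$, choosing $g$ amounts to choosing a plane $W\in\mathbb G$ orthogonal to $\pi_\theta$. Consider the bundle over $\mathbb G$ whose fibre at $W$ is the $3$-sphere of rays $\R_+y$ in $\partial C_W$. The map $x\mapsto(W(x),-\R_+\pi_\theta)$ identifies $\cQ$ with the open subset $\{y_4<0\}$ of this bundle. This proves (1). As $v$ is a sum of vectors of $\partial C_W$, this open set meets every fibre when $v_4<0$. Only countably many points of a fibre correspond to rational matrices, and so we get (2).

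Let $w$ satisfy~\eqref{eq:wall} and be orthogonal to some $W\in\mathbb G$. We have $0<\acou vw<2n$, so $w$ is not proportional to the primitive vector $v$. Its projection to $v^\perp\otimes\R$ is thus a nonzero vector of $\frac1{2n}v^\perp$. It lies in the negative definite space $W^\perp\cap (v^\perp\otimes\R)$, and its square is at least $-2n$. When $W$ stays in a compact set there are finitely many such vectors. Each of them defines a submanifold of codimension $3$. This proves (3).

Finally, suppose that $v=w+w'$ with $w,w'\in L\cap C_W$ nonzero. They are not proportional, because $v$ is primitive. Since $W^\perp$ is Lorentzian, $\acou w{w'}>0$, and so $w$ satisfies~\eqref{eq:wall}.
\end{proof}

We shall use (4) together with the following remark. A vector $y\in W(x)^\perp$ such that $\acou yy\geq0$ and $r_\theta(y)>0$ lies in $C_{W(x)}$, since it pairs positively with $-\pi_\theta$.

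\begin{lemma}\label{lem:irr}
If $W(x)$ is regular, then every element of $M_x$ is irreducible.
\end{lemma}
\begin{proof}
Otherwise there is a nontrivial parallel projection, and the instanton is a sum of two instantons with the same $F^+$. Let $w$ and $w'$ be their classes. We have $c_\theta(w)^+/r_\theta(w)=c_\theta(v)^+/r_\theta(v)$, which means that $w\perp W(x)$. By~\eqref{eq:action} and the remark above, $w\in C_{W(x)}$. The same holds for $w'$. This contradicts Lemma~\ref{lem:W}(4).
\end{proof}

\section{A Bernstein Inequality for Irrational Tori}\label{sec:Bernstein}
For $R\geq1$ we set
\[
 \beta_\theta(R)=\sup\big\{\|y\|;\ y\in\cA_\theta,\ \|y\|_0\leq1,\ y_k=0\text{ for }|k|_\infty>R\big\}.
\]
The Cauchy--Schwarz inequality gives $\beta_\theta(R)\leq CR^2$. This is the estimate behind the embedding of $\cH^{(s)}$, $s>2$, into the $C^*$-algebra~\cite[Appendix~A]{HLP}. It is sharp for $\theta=0$. In this section we improve it by a form of Weyl differencing.

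\begin{proposition}\label{prop:Bernstein}
Let $\theta_0$ be irrational and $\epsilon>0$. There are $R_0\geq1$ and a neighborhood of $\theta_0$ on which $\beta_\theta(R)\leq\epsilon R^2$ for all $R\geq R_0$.
\end{proposition}
\begin{proof}
Set $\gamma(k)=e^{-\pi|k|^2/R^2}$. On $\cH\otimes\cH$ consider the unitaries $Z^k=U^k\otimes U^{-k}$ and the selfadjoint operator $Z=\sum\gamma(k)Z^k$. For unit vectors $\xi,\zeta\in\cH$ we have
\[
 \sum_k\gamma(k)\,|(U^k\xi|\zeta)|^2=\big(Z(\xi\otimes\zeta)\,|\,\zeta\otimes\xi\big)\leq\|Z\|.
\]
Since $\gamma(k)\geq e^{-4\pi}$ for $|k|_\infty\leq R$, the Cauchy--Schwarz inequality gives $\beta_\theta(R)^2\leq e^{4\pi}\|Z\|$.

We have $Z^kZ^l=e^{2\pi il\cdot\theta k}Z^{k+l}$. Thus the coefficient of $Z^m$ in $Z^2$ is $\sum_k\gamma(k)\gamma(m-k)e^{2\pi im\cdot\theta k}$. By Poisson summation its modulus is at most
\[
 \tfrac14R^4e^{-\pi|m|^2/2R^2}\varphi_R(\theta m),\qquad\text{where }\varphi_R(t)=\sum_{l\in\Z^4}e^{-\pi R^2|t-l|^2/2}.
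\]
As $\|Z\|^2=\|Z^2\|$, we obtain
\begin{equation}\label{eq:Theta}
 R^{-8}\beta_\theta(R)^4\leq C\,\Theta_\theta(R),\qquad \Theta_\theta(R):=R^{-4}\sum_me^{-\pi|m|^2/2R^2}\varphi_R(\theta m).
\end{equation}

Fix $\rho\geq1$. For $R\geq\rho$ we have
\[
 \varphi_R(t)\leq\varphi_\rho(t)=4\rho^{-4}\sum_ke^{-2\pi|k|^2/\rho^2}e^{2\pi ik\cdot t}.
\]
As $R\to\infty$, the Gaussian average over $m$ of $e^{2\pi ik\cdot\theta_0m}$ tends to $0$, unless $k$ lies in $\Gamma=\{k;\ \theta_0k\in\Z^4\}$. This subgroup has rank at most $3$, because $\theta_0$ is irrational. Hence
\[
 \limsup_{R\to\infty}\Theta_{\theta_0}(R)\leq C\rho^{-4}\sum_{k\in\Gamma}e^{-2\pi|k|^2/\rho^2}=O(\rho^{-1}).
\]
Therefore $\Theta_{\theta_0}(R)\to0$. For fixed $R$ the function $\Theta_\theta(R)$ is continuous in $\theta$. So by~\eqref{eq:Theta} we can choose $R_0$ such that $R_0^{-2}\beta_\theta(R_0)$ is as small as we like near $\theta_0$.

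Finally, for $R\geq R_0$ the lattice cube of size $R$ is covered by $O((R/R_0)^4)$ translates of the cube of size $R_0$. Each $U^k$ is unitary. Thus the Cauchy--Schwarz inequality gives $\beta_\theta(R)\leq C(R/R_0)^2\beta_\theta(R_0)$, and the result follows.
\end{proof}

\section{Parallel Transport and Frames}\label{sec:frames}
In this section $(E,\nabla)$ is any module with a connection. We construct frames of $E$ whose covariant derivatives are controlled by the curvature alone. The constants denoted by $C$ do not depend on $\theta$, $N$, $E$ or $\nabla$.

\subsection{Averages of parallel transport}
For $s\in\R^4$ let $P_s=\exp(\sum s_j\nabla_j)$. The Dyson series shows that $P_s$ is the restriction to $E$ of $u_s\alpha_s$, where $u_s\in M_N(\cA_\theta)$ is unitary and smooth in $s$. Thus $P_s$ is unitary on $\cH_E$, and $\sigma_s=\op{Ad}P_s$ is a $*$-automorphism of $\cB$. Moreover,
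\[
 P_s(\xi y)=(P_s\xi)\alpha_s(y),\qquad (P_s\xi)(P_s\eta)^*=\sigma_s(\xi\eta^*),\qquad \xi,\eta\in E,\ y\in\cA_\theta .
\]
Set
\[
 H_j(s)=\int_0^1\sum_ls_l\,\sigma_{ts}(F_{lj})\,dt,\qquad G_j(s)=\int_0^1H_j(ts)\,dt .
\]
Differentiating $P_{ts}\nabla_jP_{-ts}$ in $t$ gives $P_s\nabla_jP_{-s}=\nabla_j+H_j(s)$. Duhamel's formula then gives $\partial_{s_j}P_s=(\nabla_j+G_j(s))P_s$. Consequently, for $y\in\cB$,
\begin{equation}\label{eq:sigma}
 \nabla_j\sigma_s(y)=\sigma_s(\nabla_jy)-[H_j(s),\sigma_s(y)],\qquad
 \partial_{s_j}\sigma_s(y)=\nabla_j\sigma_s(y)+[G_j(s),\sigma_s(y)].
\end{equation}

Let $\Omega=\{|s|<\frac12\}$. For $b\in C_c^\infty(\Omega;\cB)$ we define a bounded operator on $\cH_E$ by $T_b=\int b(s)P_s\,ds$. An integration by parts gives
\begin{equation}\label{eq:Tb}
 \nabla_jT_b=T_{b_j},\qquad\text{where } b_j=\nabla_jb-\partial_{s_j}b-bG_j .
\end{equation}
In particular, $T_b$ maps $\cH_E$ into $E$.

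\begin{lemma}\label{lem:Sobolev}
For all $\xi\in E$ we have $\|\xi\|^2\leq C\sum_{|J|\leq5}\|\nabla_J\xi\|_0^2$.
\end{lemma}
\begin{proof}
We have $\|\xi\|^2=\|\xi^*\xi\|\leq\sum_k|\tau(U^{-k}\xi^*\xi)|$. Integrate by parts five times, using $\partial_j(\xi^*\eta)=(\nabla_j\xi)^*\eta+\xi^*\nabla_j\eta$. This bounds the $k$-th term by $C(1+|k|)^{-5}\sum_{|J|\leq5}\|\nabla_J\xi\|_0^2$.
\end{proof}

The next identity is a covariant form of Plancherel's formula.

\begin{lemma}\label{lem:Plancherel}
We have $\|T_b\|_{\HS}^2=\tau(\int bb^*ds)$. For every orthonormal basis $(f_l)$ of $\cH_E$,
\begin{equation}\label{eq:Plancherel}
 \sum_l(T_bf_l)(T_bf_l)^*=\int b(s)b(s)^*\,ds ,
\end{equation}
and the series converges absolutely in the $C^*$-norm.
\end{lemma}
\begin{proof}
Let $(e_m)$ be the canonical basis of $\cA_\theta^N$. We first use the Parseval frame $(pe_mU^k)_{m,k}$ of $\cH_E$ in place of $(f_l)$. With $\eta_m(s)=b(s)P_s(pe_m)$ we have
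\[
 T_b(pe_mU^k)=\Big(\int e^{2\pi ik\cdot s}\eta_m(s)\,ds\Big)U^k .
\]
The factor $U^k$ cancels in~\eqref{eq:Plancherel}, and $\Omega$ lies in a fundamental domain of $\Z^4$. So Parseval's identity shows that the sum is $\sum_m\int\eta_m\eta_m^*=\int b\,\sigma_s(p)\,b^*=\int bb^*$. Taking the trace gives the Hilbert--Schmidt norm.

By~\eqref{eq:Tb} all the operators $\nabla_JT_b$ are Hilbert--Schmidt. Lemma~\ref{lem:Sobolev} then gives absolute convergence for any Parseval frame. Let $\Sigma$ be the sum. For $\eta\in E$, the number $\tau(\eta^*\Sigma\eta)$ is the squared Hilbert--Schmidt norm of the anti-linear map $f\mapsto(T_bf)^*\eta$. Hence $\Sigma$ does not depend on the frame.
\end{proof}

\subsection{A covariant Bernstein inequality}

\begin{proposition}\label{prop:covariant}
Suppose that $\|F\|\leq R^2$ with $R\geq1$. For all $y\in\cB$ and $\rho\geq1$,
\[
 \|y\|\leq\beta_\theta(\rho)\|y\|_0+C\rho^{-1}\Big(\max_j\|\nabla_jy\|+R\|y\|\Big).
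\]
\end{proposition}
\begin{proof}
Let $\chi\in C_c^\infty(\Omega)$ be real with $\int\chi^2=1$, and take $b(s)=R^2\chi(Rs)p$. On the support of $b$ we have $\|G_j(s)\|\leq C|s|R^2\leq CR$. Set $\xi_l=T_bf_l$. By~\eqref{eq:Tb} and~\eqref{eq:Plancherel},
\[
 \sum_l\xi_l\xi_l^*=p,\qquad \sum_l(\nabla_j\xi_l)(\nabla_j\xi_l)^*\leq CR^2 .
\]
Thus the row $\Xi=(\xi_1,\ldots,\xi_m)$ satisfies $\|\Xi\|\leq1$ and $\|\nabla_j\Xi\|\leq CR$ for every $m$. The matrix $Y=\Xi^*y\,\Xi\in M_m(\cA_\theta)$ therefore satisfies
\[
 \|Y\|_0\leq\|y\|_0,\qquad\|\partial_jY\|\leq\|\nabla_jy\|+CR\|y\| .
\]

Choose $\psi\in\cS(\R^4)$ such that $\hat\psi$ is supported in $[-1,1]^4$, $|\hat\psi|\leq1$ and $\hat\psi(0)=1$. Set $Y'=\int\psi(s)\alpha_{s/\rho}(Y)ds$. Then $\|Y-Y'\|\leq C\rho^{-1}\max\|\partial_jY\|$. The entries of $Y'$ have frequencies in the cube of size $\rho$, and so
\[
 \|Y'\|\leq\Big(\sum_{l,l'}\|Y'_{ll'}\|^2\Big)^{1/2}\leq\beta_\theta(\rho)\|Y\|_0 .
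\]
This bounds $\|Y\|$ by the right-hand side of the statement. As $m\to\infty$ we have $\Xi Y\Xi^*\to y$ in norm, and hence $\|y\|\leq\liminf\|Y\|$.
\end{proof}

\subsection{Finite frames}
The next result plays the role of a gauge fixing theorem.

\begin{proposition}\label{prop:frame}
Suppose that $\tau(p)\leq c_0$ and $\|\nabla_JF\|\leq c_{|J|}$ for all $J$. Then $(E,\nabla)$ is isomorphic to $(q\cA_\theta^m,q\partial+a')$, where the integer $m$, and bounds in $\cS$ for $q$ and $a'$, depend only on the sequence $(c_l)$.
\end{proposition}
\begin{proof}
In this proof the constants may depend on $(c_l)$. Let $T=T_b$, where $b=\chi p$ and $\chi$ is as above. By~\eqref{eq:sigma} and induction, every derivative $\partial_s^\alpha\nabla_JG_j(s)$ is bounded on $\Omega$. Thus~\eqref{eq:Tb} and Lemma~\ref{lem:Plancherel} give
\begin{equation}\label{eq:HS}
 \|\nabla_JT\|_{\HS}\leq C_J\qquad\text{for all }J .
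\end{equation}

Let $0<\epsilon\leq1$ and $S_\epsilon=\int\epsilon^{-4}\chi(s/\epsilon)^2P_s\,ds$. Since $\|(1-P_s)\xi\|_0\leq\sum|s_j|\|\nabla_j\xi\|_0$, we have $\|T-S_\epsilon T\|_{\HS}\leq C\epsilon$. By Lemma~\ref{lem:Plancherel} the operator $S_\epsilon T$ is a product of two Hilbert--Schmidt operators, and its trace norm is at most $C_\epsilon$. Its $l$-th singular value is then at most $C_\epsilon/l$. Hence, for every $m$, there is an orthogonal projection $\Pi$ of rank $m$ on $\cH_E$ such that
\[
 \|T(1-\Pi)\|_{\HS}\leq C\epsilon+C_\epsilon m^{-1/2}.
\]
If $\bar J$ is the reversed word, an integration by parts gives
\[
 \|\nabla_JT(1-\Pi)\|_{\HS}^2\leq\|\nabla_{\bar J}\nabla_JT\|_{\HS}\,\|T(1-\Pi)\|_{\HS}.
\]

Take an orthonormal basis $(f_l)$ such that $f_1,\ldots,f_m$ span the range of $\Pi$, and set $\xi_l=Tf_l$. By~\eqref{eq:HS} and Lemma~\ref{lem:Sobolev} we can fix $\epsilon$, and then $m$, so that $\sum_{l>m}\|\xi_l\|^2\leq\frac12$. By~\eqref{eq:Plancherel} the element $\Sigma=\sum_{l\leq m}\xi_l\xi_l^*$ satisfies $\frac12p\leq\Sigma\leq p$. All the covariant derivatives of $\xi_1,\ldots,\xi_m$ are bounded in the $C^*$-norm, again by~\eqref{eq:HS} and Lemma~\ref{lem:Sobolev}. The same holds for $\Sigma^{-1/2}$, by Cauchy's formula.

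The row $\Xi=\Sigma^{-1/2}(\xi_1,\ldots,\xi_m)$ satisfies $\Xi\Xi^*=p$. Thus $q=\Xi^*\Xi$ is a projection, and $\Xi^*$ is a unitary map from $E$ onto $q\cA_\theta^m$. It carries $\nabla_j$ to $q\partial_j+\Xi^*(\nabla_j\Xi)q$. The Leibniz rule gives the bounds.
\end{proof}

\section{Curvature Estimates and Compactness}\label{sec:compact}

\subsection{Curvature estimates}
We first adapt the method of Bernstein and Shi. States take the place of points in the maximum principle.

\begin{lemma}\label{lem:Shi}
If $d_\nabla^*F=0$ and $\|F\|\leq R^2$, then $\|\nabla_JF\|\leq C_{|J|}R^{2+|J|}$ for all $J$. The constants are uniform for $g$ in a compact set.
\end{lemma}
\begin{proof}
We use a $g$-orthonormal basis. All the relations below are homogeneous, so after dividing the $\nabla_j$ by $R$ we may assume that $R=1$. Let $\cL=\sum\nabla_j^2$, acting on $\cB$. By the Bianchi identity and the Yang--Mills equation, $\cL\nabla_JF_{jk}$ is a universal linear combination of commutators of components of $\nabla_{J'}F$ and $\nabla_{J''}F$, with $|J'|+|J''|=|J|$.

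Let $N_l$ be the sum of $y^*y$ over all components $y$ of $\nabla_JF$ with $|J|=l$. We have $\cL(y^*y)=(\cL y)^*y+y^*\cL y+2\sum(\nabla_jy)^*\nabla_jy$. Hence
\[
 \cL N_l\geq2N_{l+1}-C_l\|N_l\|^{1/2}\sum_{l'+l''=l}\|N_{l'}\|^{1/2}\|N_{l''}\|^{1/2}.
\]
Assume that $N_0,\ldots,N_{l-1}$ are bounded. Set $Q=N_l+\lambda N_{l-1}$ with $\lambda\geq1$. Then
\[
 \cL Q\geq2\lambda N_l-C\|N_l\|-C\lambda ,
\]
where $C\geq 1$ does not depend on $\lambda$.

Choose a state $\phi$ such that $\phi(Q)=\|Q\|$. The function $s\mapsto\phi(\sigma_s(Q))$ is maximal at $s=0$, and so $\phi(\cL Q)\leq0$. Moreover, $\phi(N_l)\geq\|N_l\|-\lambda\|N_{l-1}\|$. Therefore
\[
 (2\lambda-C)\|N_l\|\leq2\lambda^2\|N_{l-1}\|+C\lambda .
\]
Taking $\lambda=C$ completes the induction.
\end{proof}

\begin{proposition}\label{prop:apriori}
Let $x_0=(\theta_0,g_0)\in\cQ$ with $\theta_0$ irrational. Then $\|F\|$ is bounded on the union of the sets $M_x$, for $x$ near $x_0$.
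\end{proposition}
\begin{proof}
By~\eqref{eq:action} there is $Y$ such that $\|F_{jk}\|_0\leq Y$ for all these instantons. Set $R^2=\|F\|$ and assume that $R\geq1$. Apply Proposition~\ref{prop:covariant} with $\rho=\lambda R$ to a component of $F$ of largest norm. With Lemma~\ref{lem:Shi} this gives
\[
 R^2\leq\beta_\theta(\lambda R)Y+C\lambda^{-1}R^2 .
\]
Fix $\lambda\geq\max(1,2C)$, so that $R^2\leq2Y\beta_\theta(\lambda R)$. Now apply Proposition~\ref{prop:Bernstein} with $2\epsilon\lambda^2Y<1$. For $\theta$ near $\theta_0$ we get $\lambda R<R_0$.
\end{proof}

\begin{definition}
$\cP$ is the set of $x_0\in\cQ$ such that $W(x_0)$ is regular and the conclusion of Proposition~\ref{prop:apriori} holds at $x_0$. We call $x=(\theta,g)$ \emph{rational} when $\theta$ is rational and $\Lambda_g^+$ is defined over $\Q$.
\end{definition}

\begin{lemma}\label{lem:P}
The set $\cP$ is open, nonempty and connected. It contains every $x\in\cQ$ such that $\theta$ is irrational and $W(x)$ is regular. The rational points are dense in $\cP$.
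\end{lemma}
\begin{proof}
Openness follows from the definition and Lemma~\ref{lem:W}(3), and it implies the last assertion. The second assertion is Proposition~\ref{prop:apriori}. Thus the closed set $\cQ\setminus\cP$ lies in a countable union of submanifolds of codimension at least $3$, namely the preimages of the walls and the slices where $\theta$ is a fixed rational matrix. Such a set does not disconnect $\cQ$.
\end{proof}

\subsection{Compactness}
Let $\theta_i\to\theta$. We say that modules with connections over the algebras $\cA_{\theta_i}$ \emph{converge} to $(p\cA_\theta^N,p\partial+a)$ when they are isomorphic to $(p_i\cA_{\theta_i}^N,p_i\partial+a^i)$, with $(p_i,a^i)\to(p,a)$ in $\cS$.

\begin{proposition}\label{prop:compact}
Let $x_i\to x$ in $\cP$. Every sequence of elements of $M_{x_i}$ has a subsequence which converges to an element of $M_x$.
\end{proposition}
\begin{proof}
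By the definition of $\cP$, Lemma~\ref{lem:Shi} and Proposition~\ref{prop:frame}, the instantons are given by pairs $(p_i,a^i)$ of a fixed size which are bounded in $\cS$. A subsequence converges. The product is jointly continuous, so the limit of the $p_i$ is a projection in $M_N(\cA_\theta)$, and the curvatures and Chern characters converge. Thus the limit is an instanton of class $v$.
\end{proof}

\begin{lemma}\label{lem:deform}
Let $\theta_i\to\theta$, and let $\nabla=p\partial+a$ be a connection on $E=p\cA_\theta^N$.
\begin{enumerate}
\item For large $i$ there are connections $\nabla^i=p_i\partial+a^i$ on modules $E_i=p_i\cA_{\theta_i}^N$ of the same class as $E$, such that $(p_i,a^i)\to(p,a)$ in $\cS$.
\item Suppose that a sequence converges to a pair isomorphic to $(E,\nabla+b)$. Then for large $i$ its terms are isomorphic to $(E_i,\nabla^i+b_i)$, with $b_i\to b$ in $\cS$.
\item Limits are unique up to isomorphism.
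\end{enumerate}
\end{lemma}
\begin{proof}
Computed in $M_N(\cA_{\theta_i})$, the element $z_i=p^2-p$ tends to $0$ in $\cS$. Take $p_i=\frac12+(p-\frac12)(1+4z_i)^{-1/2}$ and $a^i=p_iap_i$. The binomial series shows that $p_i\to p$ in every weighted $\ell^1$-norm. The classes converge, and so they are eventually constant.

For (2), let the sequence be given by projections $p_i'\to p'$, and let $u$ be an isomorphism from the limit onto $(E,\nabla+b)$. The unitary parts of $p_iup_i'$ are module isomorphisms which converge to $u$ in $\cS$. We transport the connections by them.

For (3), let $u_i$ be isomorphisms between two convergent presentations of the same sequence. Then $\|u_i\|=1$ and $\partial_ju_i=u_i\tilde a'^{\,i}_j-\tilde a^i_ju_i$. By induction $(u_i)$ is bounded in $\cS$. Any of its limit points is an isomorphism between the two limits.
\end{proof}

\section{Dependence of the Moduli Spaces on the Parameters}\label{sec:moduli}
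For fixed $x$, the construction of the moduli space is that of~\cite[Chapter~4]{DK}. However, multiplication by a fixed element is not norm continuous in $\theta$ on Sobolev spaces. So we cannot use the implicit function theorem with respect to $\theta$. We use uniform estimates instead.

Let $\mathfrak g$ be the space of skew-adjoint elements of $\cB$. For a connection $\nabla$ consider the elliptic operator
\[
 D:\mathfrak g\otimes\Lambda^1\to\mathfrak g\otimes(\Lambda^0\oplus\Lambda_g^+),\qquad Da=\big(\nabla^*a,\sqrt2(d_\nabla a)^+\big).
\]
Its range consists of \emph{traceless} elements, by which we mean elements annihilated by $\tau$. The Weitzenb\"ock formula on flat space only uses the relations $[\nabla_j,\nabla_k]=\op{ad}F_{jk}$, and it says that $DD^*-\nabla^*\nabla$ is linear in $\op{ad}F^+$. So for an instanton $DD^*=\nabla^*\nabla$. If the instanton is irreducible, then $D^*$ is injective on traceless elements.

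For $\omega\in\Lambda_g^+$ and $a,b\in\mathfrak g\otimes\Lambda^1$ we set
\begin{equation}\label{eq:Omega}
 \Omega_\omega(a,b)=-\tau(a\wedge b)\wedge\omega .
\end{equation}
These are the K\"ahler forms of the flat hyperk\"ahler structure that the $L^2$-metric defines on the space of connections. Up to a constant, $(F^\circ)^+$ is the hyperk\"ahler moment map of the unitary group of $\cB$ modulo scalars.

\begin{proposition}\label{prop:family}
The following holds.
\begin{enumerate}
\item For $x\in\cP$, the set $M_x$ is a compact smooth manifold (possibly empty) with tangent spaces $\ker D$. The $L^2$-metric is hyperk\"ahler, with K\"ahler forms~\eqref{eq:Omega}.
\item Let $x_i\to x$ in $\cP$. For large $i$ there are diffeomorphisms $M_x\to M_{x_i}$ under which the metrics and K\"ahler forms converge in the $C^\infty$-topology to those of $M_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
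Let $x_i\to x$ in $\cP$, the constant sequence being allowed. Fix $(E,\nabla)\in M_x$, and let $(E_i,\nabla^i)$ be as in Lemma~\ref{lem:deform}(1). We identify the spaces $\Lambda^+_{g_i}$ by means of convergent orthonormal bases. Let $D_i$ be the operator attached to $\nabla^i$ and $g_i$. All the constants below are independent of $i$, for $i$ large.

\emph{Step 1: Linear estimates.} The operators $D_i$ and $D_i^*$ satisfy uniform elliptic estimates. By Lemma~\ref{lem:irr} the operator $D^*$ is injective on traceless elements. Arguing by contradiction with Rellich's theorem, we get $\|y\|_{s+1}\leq C_s\|D_i^*y\|_s$ for traceless $y$ and $s\geq0$. In the same way, $\|y\|_{s+1}\leq C_s\|\nabla^iy\|_s$. Hence $R_i=D_i^*(D_iD_i^*)^{-1}$ is a right inverse of $D_i$ on traceless elements, and it is uniformly bounded from $\cH^{(s)}$ to $\cH^{(s+1)}$.

For $h\in\ker D$ set $j_ih=(1-R_iD_i)(p_ihp_i)$. Then $j_ih\in\ker D_i$ and $j_ih\to h$ in $\cS$. For large $i$ the map $j_i:\ker D\to\ker D_i$ is injective. It is also onto. Otherwise, unit vectors of $\ker D_i$ orthogonal to its range would subconverge to a unit vector of $\ker D$ orthogonal to $\ker D$.

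\emph{Step 2: Solutions in Coulomb gauge.} The connection $\nabla^i+a$ is an instanton with $(\nabla^i)^*a=0$ if and only if
\[
 D_ia+q_i(a)+e_i=0,\qquad\text{where } q_i(a)=\big(0,\sqrt2(a\wedge a)^+\big).
\]
Here $e_i$ is a constant multiple of the traceless self-dual curvature of $\nabla^i$, so that $e_i\to0$ in $\cS$. All three terms are traceless. The equation holds if and only if, for some $h\in\ker D$,
\begin{equation}\label{eq:Kuranishi}
 a=j_ih-R_i\big(q_i(a)+e_i\big).
\end{equation}
For $h$ in a fixed small ball, the right-hand side is a uniform contraction of a fixed small ball of $\cH^{(3)}$. Its fixed point $a_i(h)$ is smooth in $h$. Since $R_i$ gains one derivative, \eqref{eq:Kuranishi} and its derivatives in $h$ show that $a_i(h)$ and all its $h$-derivatives are bounded in $\cS$. Any limit point of $a_i(h)$ is a small solution of the same problem at $x$, and this solution $a(h)$ is unique. Therefore $a_i\to a$ in the $C^\infty$-topology of maps with values in $\cS$.

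\emph{Step 3: Slices.} If $\|b\|_3$ is less than a fixed small number, then $\nabla^i+b$ is isomorphic to $\nabla^i+b'$, where $(\nabla^i)^*b'=0$ and $\|b'\|_3\leq C\|b\|_3$. Indeed, for a gauge transformation $e^\chi$ with $\chi$ traceless, the Coulomb condition reads
\[
 (\nabla^i)^*\nabla^i\chi=(\nabla^i)^*\big(b+\text{terms of higher order in }(b,\chi,\nabla^i\chi)\big).
\]
By Step~1 it is solved by a uniform contraction in $\cH^{(4)}$. The solution is smooth and depends smoothly on $b$.

Next, suppose that $b$ and $b'$ are both small and in Coulomb gauge, and that a unitary $u$ carries $\nabla^i+b$ to $\nabla^i+b'$. Then $\nabla^iu=ub-b'u$. The traceless part $u_0$ of $u$ thus satisfies $(\nabla^i)^*\nabla^iu_0=(\nabla^i)^*(u_0b-b'u_0)$. Pairing with $u_0$ gives
\[
 \|\nabla^iu_0\|_0\leq C\big(\|b\|_3+\|b'\|_3\big)\|u_0\|_0 .
\]
By Step~1 this forces $u_0=0$, and so $b=b'$.

It follows that $\kappa_i(h)=[\nabla^i+a_i(h)]\in M_{x_i}$ and $\kappa(h)=[\nabla+a(h)]\in M_x$ are injective on a fixed ball. There is a smaller ball $\cU$ with the following property:
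\begin{equation}\label{eq:charts}
 \text{if $m_i\in M_{x_i}$ converges to $\kappa(h)$, $h\in\cU$, then $m_i=\kappa_i(h_i)$ for large $i$, with $h_i\to h$.}
\end{equation}
To see this, use Lemma~\ref{lem:deform}(2) and put the resulting connections in Coulomb gauge. By Step~2 we get $m_i=\kappa_i(h_i)$ with $h_i$ small. Any limit point $h'$ of $(h_i)$ satisfies $\kappa(h')=\kappa(h)$ by Lemma~\ref{lem:deform}(3), and hence $h'=h$.

\emph{Step 4: Proof of (1).} Take $x_i=x$. By Step~3 the maps $\kappa$ form a smooth atlas of $M_x$, which defines the topology of convergence. This topology is Hausdorff by Lemma~\ref{lem:deform}(3), and compact by Proposition~\ref{prop:compact}. The space $\ker D$ is invariant under the quaternions. The forms~\eqref{eq:Omega} are constant on the space of connections and basic on the zero set of the moment map. So they descend to closed forms on $M_x$, and the metric is hyperk\"ahler as in~\cite{HKLR}.

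\emph{Step 5: Proof of (2).} By Steps~2 and~3 the maps $\kappa_i$ are charts of $M_{x_i}$. In these charts the K\"ahler forms are the pull-backs of~\eqref{eq:Omega} by $a_i$, and so they converge smoothly. So do the metrics, which are determined algebraically by the three forms.

Choose finitely many charts $\kappa^\nu$ such that the images of the balls $\frac12\cU^\nu$ cover $M_x$. By Proposition~\ref{prop:compact} and~\eqref{eq:charts}, the images of these balls under the $\kappa_i^\nu$ cover $M_{x_i}$ for large $i$. By~\eqref{eq:charts} the transition maps converge locally uniformly to those of $M_x$. By Lemma~\ref{lem:deform}(3), overlaps of the charts $\kappa_i^\nu$ can only accumulate on overlaps of the $\kappa^\nu$. The transition maps are isometries between smoothly convergent metrics, and so they converge in $C^\infty$. We can then glue the maps $\kappa_i^\nu\circ(\kappa^\nu)^{-1}$ into the required diffeomorphisms, exactly as in the proof of the Cheeger--Gromov theorem~\cite[\S11.3]{Pe}.
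\end{proof}

\section{Rational Parameters}\label{sec:rational}
In this section $x=(\theta,g)\in\cP$ is rational. We identify $M_x$ with a moduli space of stable bundles and compute its periods.

\subsection{Reduction to an ordinary torus}
We recall a standard description of $\cA_\theta$. Let $\varpi$ be an irreducible representation of the $C^*$-algebra. It has finite dimension $\nu$. We have $\alpha_{\theta m}=\op{Ad}U^m$ for $m\in\Z^4$. Thus $y\mapsto(s\mapsto\varpi(\alpha_sy))$ maps $\cA_\theta$ into the algebra of smooth $\Z^4$-periodic functions $f:\R^4\to M_\nu(\C)$ such that
\[
 f(s+\theta m)=\varpi(U^m)f(s)\varpi(U^m)^* .
\]
By Schur's lemma the $k$-th Fourier coefficient of such a function is a multiple of $\varpi(U^k)$. So this map is an isomorphism.

Hence $\cA_\theta$ is the algebra of sections of a flat bundle of matrix algebras over the torus $S=\R^4/(\Z^4+\theta\Z^4)$. Its monodromy is a projective representation $\gamma\mapsto u_\gamma$ of a lattice. We can normalize it so that $u_\gamma u_{\gamma'}=e^{i\pi B(\gamma,\gamma')}u_{\gamma+\gamma'}$, where $B$ is a real alternating form. The factors of automorphy $e^{-i\pi B(\gamma,s)}u_\gamma$ define a Hermitian bundle $V$ on $S$. It carries the connection $d+i\pi B(s,ds)$, which has constant scalar curvature, and $\cA_\theta=C^\infty(S,\op{End}V)$.

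By Morita equivalence, modules with connections over $\cA_\theta$ correspond to Hermitian bundles with connections on $S$, via $E=C^\infty(S,\op{Hom}(V,G))$. The curvatures of $E$ and $G$ differ by the constant scalar curvature of $V$. The trace on $\cB=C^\infty(S,\op{End}G)$ is $\nu^{-1}$ times the average of the fibre trace. Identify $H^*(S,\R)$ with constant forms, and set $b=\nu^{-1}c_1(V)$. We obtain an isomorphism $\Psi:L\to H^{\mathrm{ev}}(S,\Z)$, which sends the class of $E$ to $\op{ch}(G)$, such that
\begin{equation}\label{eq:Psi}
 e^{\iota_\theta}\mu=\nu^{-1}e^{-b}\Psi(\mu).
\end{equation}
By~\eqref{eq:Psi} it multiplies the form of $L$ by a positive constant, if $H^{\mathrm{ev}}(S,\Z)$ carries the Mukai pairing. Both lattices are unimodular, and so $\Psi$ is an isometry. Write $v'=\Psi(v)=(\rho,\xi,\chi)$, where $\rho>0$. It follows from~\eqref{eq:W} and~\eqref{eq:Psi} that
\begin{equation}\label{eq:PsiW}
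 \Psi(W(x))=\{y_\omega;\ \omega\in\Lambda_g^+\},\qquad y_\omega:=\big(0,\ \omega,\ \rho^{-1}\xi\wedge\omega\big).
\end{equation}

The class $\xi^+$ is rational. Choose a nonzero integral class $H\in\Lambda_g^+$ such that $\xi^+\in\R H$. Give $S$ the complex structure, compatible with $g$, whose K\"ahler form is a positive multiple of $H$. Then $(S,H)$ is a polarized abelian surface, and $\xi$ has type $(1,1)$. The instantons of class $v$ are exactly the Hermitian--Einstein connections on bundles with Chern character $v'$.

\subsection{Stable sheaves}
Stability always means slope stability with respect to $H$.

\begin{lemma}\label{lem:stable}
Every semistable torsion-free sheaf on $S$ with Chern character $v'$ is stable and locally free.
\end{lemma}
\begin{proof}
We identify $L$ with $H^{\mathrm{ev}}(S,\Z)$ by $\Psi$. By Bogomolov's inequality~\cite[\S3.4]{HL}, the Chern character of a semistable torsion-free sheaf has nonnegative square. If its slope is that of $v'$, then it is orthogonal to $y_H$. It is orthogonal to $y_\omega$ for $\omega$ of type $(2,0)+(0,2)$, since it is algebraic. By~\eqref{eq:PsiW} it then lies in $C_{W(x)}$.

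A strictly semistable sheaf is an extension of two such sheaves. If a semistable sheaf $G$ is not locally free, then $v'=\op{ch}(G^{**})+(0,0,-l)$ with $l>0$. Here $G^{**}$ is semistable, and $(0,0,-l)$ is a positive multiple of $-\pi_\theta\in C_{W(x)}$. Both cases contradict Lemma~\ref{lem:W}(4).
\end{proof}

For $y=(y_0,y_2,y_4)$ we set $y^\vee=(y_0,-y_2,y_4)$.

\begin{theorem}[Mukai~\cite{Mu}, Yoshioka~{\cite[Theorems~0.1 and~0.2]{Yo1}}]\label{thm:Yoshioka}
Let $(S,H)$ be a polarized abelian surface. Let $v'$ be a primitive algebraic class of positive rank and square $2n\geq6$, such that every semistable sheaf with Chern character $v'$ is stable.
\begin{enumerate}
\item The moduli space $M_H(v')$ of these sheaves is a projective manifold, deformation equivalent to $\hat S\times\op{Hilb}^n(S)$.
\item The fibres $K$ of its Albanese map are of Kummer type and have complex dimension $2n-2$.
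\item Let $\cE$ be a quasi-universal family of similitude $m$. Denote by $\vartheta(y)$ the restriction to $K$ of the degree $2$ part of $-m^{-1}\int_S\op{ch}(\cE)y^\vee$. Then $\vartheta$ is an isometry from $v'^\perp$ onto $H^2(K,\Z)$.
\end{enumerate}
\end{theorem}

The Kobayashi--Hitchin correspondence~\cite{Do,LT} identifies the complex manifold of irreducible Hermitian--Einstein connections with that of stable bundles. By Lemmas~\ref{lem:irr} and~\ref{lem:stable} we thus have $M_x=M_H(v')$. Let $K_x$ be an Albanese fibre.

\begin{proposition}\label{prop:rational}
The isometry $\vartheta\Psi:v^\perp\to H^2(K_x,\Z)$ carries $W(x)$ onto the span of the classes $[\Omega_\omega|_{K_x}]$, $\omega\in\Lambda_g^+$.
\end{proposition}
\begin{proof}
This is Donaldson's description of the $\mu$-map, adapted to unitary bundles. As $K_x$ is simply connected, on $K_x\times S$ we have $c_1(\cE)=m\xi+c'$ with $c'\in H^2(K_x)$. We also have $\op{ch}_2(\op{End}\cE)=2m\rho\op{ch}_2(\cE)-c_1(\cE)^2$. Thus
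\[
 \int_S\op{ch}_2(\op{End}\cE)\wedge\omega=2m\rho\Big(\int_S\op{ch}_2(\cE)\wedge\omega-\rho^{-1}(\xi\cdot\omega)c'\Big)=2m^2\rho\,\vartheta(y_\omega).
\]

Let $\mathbb E$ be the universal endomorphism bundle on $M_x\times S$. It exists because scalars act trivially on endomorphisms. The bundle $\op{End}\cE$ is the tensor product of $\mathbb E$ with a bundle of matrix algebras pulled back from $M_x$. So the left-hand side equals $m^2\int_S\op{ch}_2(\mathbb E)\wedge\omega$.

We compute this class with the universal connection~\cite[\S5.2]{DK}. Denote by a subscript $0$ the fibrewise trace-free part. The component of the universal curvature along $S$ is $F_0$, and its mixed component sends $a\in\ker D$ to $a_0$. Since $F_0$ is anti-self-dual, $F_0\wedge\omega=0$. Hence only the mixed component contributes, and the class is represented by a fixed nonzero multiple of the $2$-form
\[
 (a,a')\longmapsto\int_S\op{tr}(a_0\wedge a_0')\wedge\omega .
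\]
For $a\in\ker D$ the form $\op{tr}a$ is harmonic, and it is the image of $a$ under the differential of the determinant map $M_x\to\op{Pic}(S)$. This map is constant on $K_x$, so $a=a_0$ when $a$ is tangent to $K_x$. Therefore $\vartheta(y_\omega)$ is a nonzero multiple of $[\Omega_\omega|_{K_x}]$. We conclude by~\eqref{eq:PsiW}.
\end{proof}

\section{Periods and the Torelli Theorem}\label{sec:periods}

\subsection{Manifolds of Kummer type}
A \emph{parallel transport operator} $H^2(X,\Z)\to H^2(Y,\Z)$ is a map obtained by transport along a path in a smooth proper holomorphic family. Such maps can be composed and inverted. They preserve the Beauville--Bogomolov form, and the natural orientation of positive $3$-planes~\cite[\S4]{Ma}. For a hyperk\"ahler metric on $X$, let $\Pi_X\subset H^2(X,\R)$ be the span of the three K\"ahler classes. By the twistor family, the notion of parallel transport operator does not depend on the choice of a complex structure compatible with the metric.

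We use two known results. The first one is the Torelli theorem.

\begin{theorem}[Verbitsky~\cite{Ve}, Markman~{\cite[Theorem~1.3]{Ma}}]\label{thm:Torelli}
Let $X$ and $Y$ be of Kummer type. A parallel transport operator $H^2(X,\Z)\to H^2(Y,\Z)$ which preserves the Hodge structures and maps some K\"ahler class to a K\"ahler class is induced by a biholomorphism.
\end{theorem}

\begin{corollary}\label{cor:Torelli}
Let $X$ and $Y$ be of Kummer type, with hyperk\"ahler metrics. Suppose that a parallel transport operator maps $\Pi_X$ onto $\Pi_Y$. Then there is a homothety from $X$ onto $Y$ which is holomorphic for one of the complex structures of $Y$.
\end{corollary}
\begin{proof}
The three K\"ahler classes form an oriented orthogonal basis of $\Pi_X$, and they have equal lengths. So we can rescale the metric of $Y$ and rotate its complex structures in such a way that the operator matches the two triples of K\"ahler classes. Theorem~\ref{thm:Torelli} gives a biholomorphism that preserves the K\"ahler class. It is an isometry, by the uniqueness of the Ricci-flat metric in a K\"ahler class.
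\end{proof}

The second result describes the walls of the K\"ahler cone. It combines Yoshioka's theorem for moduli spaces with the deformation invariance of wall divisors.

\begin{theorem}[\cite{Yo2,Mo}; see~{\cite[\S2]{KLM}}]\label{thm:walls}
Let $K$ and $\vartheta$ be as in Theorem~\ref{thm:Yoshioka}. Let $\psi:H^2(K,\Z)\to H^2(X,\Z)$ be a parallel transport operator. Suppose that $w\in H^{\mathrm{ev}}(S,\Z)$ satisfies~\eqref{eq:wall} with respect to $v'$, and that its projection $w^\circ$ to $v'^\perp\otimes\Q$ has negative square. If $\psi\vartheta(w^\circ)$ has type $(1,1)$ on $X$, then it is not orthogonal to any K\"ahler class of $X$.
\end{theorem}

\subsection{The Manifolds $K_x$}

\begin{proposition}\label{prop:K}
Let $x\in\cP$.
\begin{enumerate}
\item $M_x$ is diffeomorphic to $\T^4\times\op{Hilb}^n(\T^4)$. Its universal cover is isometric to $\R^8\times K_x$, where $K_x$ is an Albanese fibre. This fibre is of Kummer type and has complex dimension $2n-2$.
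\item Let $x_i\to x$ in $\cP$. For large $i$ there are diffeomorphisms $f_i:K_x\to K_{x_i}$ under which the hyperk\"ahler structures converge smoothly, and $f_i^*$ is a parallel transport operator.
\end{enumerate}
\end{proposition}
\begin{proof}
Approximating $x$ by rational points, we get the first assertion from Proposition~\ref{prop:family}(2) and Theorem~\ref{thm:Yoshioka}. In particular, $M_x$ is nonempty and $b_1(M_x)=8$.

On a compact Ricci-flat manifold the harmonic $1$-forms are parallel. Thus the Albanese map of $M_x$ is locally the projection of a Riemannian product, and its fibres are mutually isometric hyperk\"ahler submanifolds. Let $x_i\to x$, and identify $M_{x_i}$ with $M_x$ by Proposition~\ref{prop:family}(2). The harmonic $1$-forms with given periods converge smoothly. Hence so do the Albanese submersions and their fibres. This gives the diffeomorphisms $f_i$.

By Kuranishi's theorem~\cite{Ku}, for large $i$ the manifold $K_{x_i}$ is a member of the Kuranishi family of $K_x$, via a diffeomorphism close to $f_i$. Thus $f_i^*$ is a parallel transport operator. Taking the $x_i$ rational shows that $K_x$ is of Kummer type. In particular it is simply connected, which gives the splitting of the universal cover.
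\end{proof}

We write $\Pi_x$ for $\Pi_{K_x}$. An isometry $\phi:v^\perp\to H^2(K_x,\Z)$ is called an \emph{adapted marking} when $\phi(W(x))=\Pi_x$. By Proposition~\ref{prop:rational} every rational point of $\cP$ has one. Different rational points correspond to different abelian surfaces, so their markings are not related a priori. The next lemma relates them.

\begin{lemma}\label{lem:marking}
Let $x_i\to x$ in $\cP$, and let $\phi_i$ be an adapted marking at $x_i$. Then, for large $i$, the map $f_i^*\phi_i$ is an adapted marking at $x$.
\end{lemma}
\begin{proof}
A positive $3$-plane in a space of signature $(3,4)$ defines a Euclidean norm, by changing the sign of the form on its orthogonal complement. The map $f_i^*\phi_i$ is an isometry for the Euclidean norms defined by $W(x_i)$ and $f_i^*\Pi_{x_i}$. These planes converge to $W(x)$ and $\Pi_x$. Therefore the sequence $(f_i^*\phi_i)$ is bounded. Since it consists of lattice maps, it takes finitely many values. Any value taken infinitely often maps $W(x)$ onto $\Pi_x$.
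\end{proof}

In particular, every point of $\cP$ has an adapted marking.

\begin{proposition}\label{prop:coherent}
There are adapted markings $\phi_x$, $x\in\cP$, such that all the maps $\phi_{x'}\phi_x^{-1}$ are parallel transport operators. Moreover, $\phi_{x_0}=\vartheta\Psi$ at some rational point $x_0$.
\end{proposition}
\begin{proof}
Let $\cP^\circ$ be the set of $x\in\cP$ such that $W(x)$ is fixed by no element of $O(v^\perp)$ other than $\pm1$. At such a point the adapted marking is unique up to sign.

The group $O(v^\perp)$ acts properly on $\mathbb G$ by isometries, so the fixed sets form a locally finite family of closed submanifolds. Suppose that $\gamma\neq\pm1$ fixes $W$. Let $\lambda_1,\lambda_2,\lambda_3$ be its eigenvalues on $W$, and $\lambda_1',\ldots,\lambda_4'$ its eigenvalues on the orthogonal complement. Its eigenvalues on $T_W\mathbb G$ are the twelve quotients $\lambda_k'/\lambda_j$. If at most one of them were different from $1$, then all the $\lambda_j$ and $\lambda_k'$ would be equal, and $\gamma$ would be scalar. Thus the fixed set of $\gamma$ has codimension at least $2$. By Lemmas~\ref{lem:W}(1) and~\ref{lem:P}, the set $\cP^\circ$ is open, dense and connected.

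Fix a rational point $x_0\in\cP^\circ$, and set $\phi_{x_0}=\vartheta\Psi$. Let $\mathscr G$ be the set of $x\in\cP$ having an adapted marking $\phi$ such that $\phi\phi_{x_0}^{-1}$ is a parallel transport operator. By Lemma~\ref{lem:marking} and Proposition~\ref{prop:K}(2), this set is closed in $\cP$.

Let $x\in\mathscr G\cap\cP^\circ$, with marking $\phi$. Let $x_i\to x$, and choose any adapted markings $\phi_i$. By Lemma~\ref{lem:marking} we have $f_i^*\phi_i=\pm\phi$ for large $i$. Changing the sign of $\phi_i$ if necessary, we see that $x_i\in\mathscr G$. Hence $\mathscr G\cap\cP^\circ$ is open. It follows that $\mathscr G$ contains $\cP^\circ$, and so $\mathscr G=\cP$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:P} the point $x=(\theta,g)$ lies in $\cP$. Part (1) follows from Propositions~\ref{prop:family} and~\ref{prop:K}, with $K(v;\theta,g)=K_x$. Part (2) is the existence of an adapted marking.

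If $W(x)=W(x')$, then the parallel transport operator $\phi_{x'}\phi_x^{-1}$ maps $\Pi_x$ onto $\Pi_{x'}$. By Corollary~\ref{cor:Torelli} the manifolds $K_x$ and $K_{x'}$ are homothetic. Conversely, let $f:K_x\to K_{x'}$ be a homothety. It preserves the $3$-dimensional spaces of parallel $2$-forms, and hence the orientations. By the Fujiki relation it preserves the Beauville--Bogomolov forms. Thus $\phi_x^{-1}f^*\phi_{x'}$ is an element of $O(v^\perp)$ that maps $W(x')$ onto $W(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $x_0$ be as in Proposition~\ref{prop:coherent}. Since $X$ and $K_{x_0}$ are deformation equivalent, there is a parallel transport operator $\psi:H^2(K_{x_0},\Z)\to H^2(X,\Z)$. Set
\[
 W=(\psi\phi_{x_0})^{-1}(\Pi_X)\in\mathbb G .
\]
We claim that $W$ is regular. Otherwise it is orthogonal to some $w$ satisfying~\eqref{eq:wall}. As in the proof of Lemma~\ref{lem:W}(3), the projection $w^\circ$ of $w$ to $v^\perp\otimes\Q$ has negative square. The class $\psi\phi_{x_0}(w^\circ)$ is orthogonal to $\Pi_X$. So it has type $(1,1)$ and is orthogonal to the K\"ahler class. This contradicts Theorem~\ref{thm:walls}.

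We have $v_4=-n<0$. By Lemma~\ref{lem:W}(2) there is $x=(\theta,g)\in\cQ$ such that $\theta$ is irrational and $W(x)=W$. This pair satisfies the assumptions of Theorem~\ref{thm:A}, and it lies in $\cP$. The map
\[
 (\phi_x\phi_{x_0}^{-1})\circ\psi^{-1}:H^2(X,\Z)\longrightarrow H^2(K_x,\Z)
\]
is a parallel transport operator, and it sends $\Pi_X$ onto $\phi_x(W)=\Pi_x$. Corollary~\ref{cor:Torelli} gives the result.
\end{proof}

Approximating $x$ by rational points and using Proposition~\ref{prop:K}(2), we obtain a consequence which makes no reference to noncommutative geometry.

\begin{corollary}
Up to scale, every Ricci-flat K\"ahler metric on a manifold of Kummer type of complex dimension at least $4$ is a smooth limit of $L^2$-metrics on Albanese fibres of compact moduli spaces of stable vector bundles over abelian surfaces.
\end{corollary}

\begin{remark}\label{rmk:rational}
The limit cannot be avoided in general. If $\theta$ is rational, then the projection of $\pi_\theta$ to $v^\perp\otimes\R$ is a nonzero rational vector orthogonal to $W(\theta,g)$. So rational matrices, and ordinary tori in particular, only give periods in a countable union of submanifolds of codimension $3$ of $\mathbb G$. If $\Pi_X$ is orthogonal to no nonzero integral class, then the matrix $\theta$ in Theorem~\ref{thm:B} has to be irrational.
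\end{remark}

\end{document}
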